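# Riemann–Roch for Artin quotient stacks, without completion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a complex linear algebraic group act on a separated algebraic space, with arbitrary stabilizers and singularities. We identify every equivariant K-group of coherent sheaves, with complex coefficients and without completing or localizing, with a group of compatible families of cycle classes on fixed loci. We give a Grothendieck–Riemann–Roch formula for the pushforward to a good moduli space. We also identify the ordinary adic completions of the higher K-groups with products of higher Chow groups, which settles a question and a conjecture of Edidin and Graham.

## 1. Introduction

Groups are complex linear algebraic groups. Spaces are separated algebraic spaces of finite type over $\mathbb C$. All K-groups, Chow groups and representation rings have complex coefficients.

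Fix $n\ge 0$. For a $G$-space $X$, let $K^G(X)$ be the $n$-th K-group of equivariant **coherent** sheaves, and put
$$CH^G(X)=\bigoplus_i CH_i^G(X,n),\qquad \widehat{CH}{}^G(X)=\prod_i CH_i^G(X,n).$$
For semisimple $h\in G$, write $G_h$ for its centralizer, $X^h$ for its fixed locus, and $\mathfrak m_h\subset R(G)$ for the ideal of characters vanishing at $h$.

### 1.1. Previous results

The equivariant Riemann–Roch problem is to describe $K^G(X)$, and its pushforward maps, in terms of algebraic cycles.

For separated Deligne–Mumford quotient stacks, the answer is the Chow group of the inertia stack. This is due to Krishna and Sreedhar [KS], following Toën [To] and Edidin–Graham [EG3]. For $n>0$ they assume that the coarse space is quasi-projective.

For positive-dimensional stabilizers, the general results describe one completion at a time.

* For $n=0$, Edidin and Graham [EG2, EG4] identify the $\mathfrak m_h$-adic completion of $K^G(X)$ with $\widehat{CH}{}^{G_h}(X^h)$. They ask whether this holds for $n>0$.
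* Krishna [Kr1, Kr2] gives higher versions for smooth quasi-projective $X$, with an adic completion of the Chow groups as target.
* Krishna and Nath [KN, Theorem 1.9], following Carlsson and Joshua [CJ], identify the *derived* completions with Borel-equivariant K-theory. Khan and Ravi [KR, Theorem D] prove Riemann–Roch for the Borel-equivariant theory.

These results do not say which families of local classes come from K-theory. Nor do they compute the pushforward to a quotient: already the map $R(\mathbb G_m)\to\mathbb C$ taking invariants is discontinuous for every $\mathfrak m_h$-adic topology. Krishna [Kr3] raises the question of a Riemann–Roch theorem without completion, and Krishna and Sreedhar [KS, §1.1] ask for a Riemann–Roch isomorphism for Artin quotient stacks.

### 1.2. New results

Let $\lambda$ be a cocharacter of $G_h$, and put $C=h\lambda(\mathbb G_m)$. The localization theorem for Chow groups gives an operator, defined in §3.2,
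$$L_\lambda:\widehat{CH}{}^{G_h}(X^h)\longrightarrow \prod_i CH_i^{G_C}(X^C,n)((s)).$$
If $X$ is a point, the source consists of invariant power series in $\xi\in\operatorname{Lie}G_h$, and $L_\lambda$ is the substitution $\xi\mapsto \xi+s\lambda$.

**Definition.** A *cycle character* is a conjugation-invariant family $c_h\in\widehat{CH}{}^{G_h}(X^h)$, indexed by the semisimple $h\in G$, that satisfies two conditions for every $h$.

* **(C1)** For every torus $S\subset G_h$, each homogeneous component of $g\mapsto c_g$ agrees with a rational function on a dense open subset of the coset $C=hS$.
* **(C2)** For every cocharacter $\lambda$ of $G_h$, the Laurent expansion at $t=e^s$ of the rational function $t\mapsto c_{h\lambda(t)}$ is $L_\lambda c_h$.

Condition (C1) makes sense because $X^g=X^C$ and $G_g=G_C$ for general $g\in C$. A rational function with values in a vector space $V$ means an element of $\mathbb C(C)\otimes V$. Let $\mathcal C(G,X)$ be the group of cycle characters. Its definition does not involve K-theory.

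In §3.1 we define maps $\tau_h:K^G(X)\to\widehat{CH}{}^{G_h}(X^h)$. For a vector bundle $V$ on a smooth $X$, the class $\tau_h(V)$ is the usual Lefschetz integrand $\operatorname{ch}_h(V)\operatorname{td}_h(T_X)$.

**Theorem A.** *For every $G$, $X$ and $n$, the map*
$$\tau=(\tau_h)_h:K^G(X)\longrightarrow\mathcal C(G,X)$$
*is an isomorphism. It commutes with proper equivariant pushforward.*

For finite stabilizers, (C1) and (C2) are vacuous, and $\mathcal C(G,X)$ is the Chow group of the inertia stack. For $G=\mathbb G_m$, let $\Sigma$ be the finite set of $\zeta$ with $X^\zeta\ne X^G$. Then a K-class is the same as the following data:

* a rational function $\varphi(t)$ with values in $CH_*(X^G,n)$, regular on $\mathbb G_m\setminus\Sigma$;
* for each $\zeta\in\Sigma$, a class in $\widehat{CH}{}^G(X^\zeta)$ whose localization to $X^G$ is $\varphi(\zeta e^s)$.

**Theorem B.** *For every $G$, $X$, $n$ and $h$, the map $\tau_h$ induces an isomorphism*
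$$\varprojlim_a K^G(X)/\mathfrak m_h^aK^G(X)\ \xrightarrow{\ \sim\ }\ \prod_iCH_i^{G_h}(X^h,n).$$
*In particular, restriction $K^G(X)\to K^{G_h}(X)$ induces an isomorphism of the completions at $h$.*

The last assertion is the conjecture stated after [EG4, Corollary 4.5]. With integral coefficients, the completion theorem fails for ordinary completions [Kr4].

**Theorem C.** *Let $G$ be connected reductive, let $G\times H$ act on $X$, and let $\pi:X\to Y$ be an $H$-equivariant good quotient by $G$. For $\alpha\in K^{G\times H}(X)$ and semisimple $k\in H$,*
$$\tau_k\big((\pi_*\alpha)^G\big)=\sum_{S\in\mathcal S}\ \sum_{C\in T/S}\ \int_C p_C\Big(\operatorname{td}_h(\mathfrak u)^{-1}\,\tau_{(h,k)}(\alpha)\big|_{Z_C}\Big)\,dh .$$

The notation is defined in §7.1. The sum is finite, $p_C$ is the Chow pushforward from a Deligne–Mumford stack proper over $Y^k$, and $\int_C$ is a contour integral over a compact torus. Thus Theorem C extends Kawasaki's formula to quotients with positive-dimensional stabilizers, singular spaces and higher K-theory.

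### 1.3. Sources of ideas

Cycle characters are modelled on the bouquets of Duflo–Vergne [DV] and on the constructions of Block–Getzler [BG] and Rosu [Ro]. Those works are topological and use smooth or holomorphic functions on the group.

Algebraic K-groups need not be finitely generated over $R(G)$. Our substitute for finite generation is Proposition 4.1. Its proof was suggested by the approximation method of Derksen and Sidman [DS].

The decomposition by local cohomology in §7 follows Teleman, Teleman–Woodward and Halpern-Leistner [Te, TW, HL2]. They obtain K-theoretic localization formulas for smooth stacks, or for derived stacks with perfect cotangent complex. Shifted contours like ours appear in Szenes–Vergne [SV].

## 2. Standard facts

On algebraic spaces, higher Chow groups mean motivic Borel–Moore homology. We use localization sequences, homotopy invariance, Chern classes and the self-intersection formula in both theories [Th1, Bl, DJK, Kh]. Both theories ignore nilpotents. We also use the following results.

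**(F1) Riemann–Roch** ([Gi, Bl]; for algebraic spaces, [Kh, KR]). There is an isomorphism $\tau:K(X)\to CH(X)$ compatible with proper pushforward and localization sequences. It satisfies $\tau(V\alpha)=\operatorname{ch}(V)\tau(\alpha)$, and $\tau(q^*\alpha)=\operatorname{td}(T_q)\,q^*\tau(\alpha)$ for smooth $q$.

**(F2) Equivariant Chow groups** [EG1, KR]. We have $CH_i^G(X,n)=CH_{i+\dim E/G}(X\times_GE,n)$. Here $E$ is an open subset of a representation, $G$ acts freely on $E$ with quasi-projective quotient, and the complement of $E$ has large codimension. These groups vanish for $i>\dim X$.

Restriction to a maximal torus $T$ of $G^0$ is injective. If $G$ is a product of general linear groups, then $CH^G(X)=CH^T(X)^W$. In that case also $K^G(X)=K^T(X)^W$ [EG4, §2.1]. Restriction from a connected solvable group to a maximal torus is an isomorphism in both theories.

**(F3) Generic slices** [Th2, Proposition 4.10]. A space with an action of a torus $T$ has a finite invariant stratification by spaces $T/D_j\times Y_j$, with $T$ acting trivially on $Y_j$. On such a stratum,
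$$K^T=R(D_j)\otimes K(Y_j),\qquad CH^T=\operatorname{Sym}\big((\operatorname{Lie}D_j)^*\big)\otimes CH(Y_j).$$

**(F4) Trivial actions.** Suppose that $G$ is diagonalizable and that a subgroup $D$ acts trivially. Then $K^G(X)=\bigoplus_\chi\chi\cdot K^{G/D}(X)$, where $\chi$ runs over lifts to $G$ of the characters of $D$.

If $T=S\times T'$ and $S$ acts trivially, then $CH^T(X)=\operatorname{Sym}(\mathfrak s^*)\otimes CH^{T'}(X)$. Dividing a group by a finite normal subgroup that acts trivially does not change the Chow groups.

For $\xi\in\mathfrak t=\operatorname{Lie}T$, let $T_\xi$ be the smallest subtorus whose Lie algebra contains $\xi$, and put $X^\xi=X^{T_\xi}$.

**Lemma 2.1.** *A diagonalizable group $D$ acting on $X$ has finitely many stabilizers. Let $i:X'\to X$ be a closed invariant subspace. There is a finite list $D_j$ of stabilizers of points of $X\setminus X'$, possibly with repetitions, with the following property. If each character $\chi_j$ is trivial on $D_j$, then $\prod(1-\chi_j)$ kills the kernel and cokernel of $i_*$ on $K^D$, and $\prod c_1(\chi_j)$ kills them on $CH^D$.*

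*Proof.* Embed $D$ in a torus $T$ and replace $X$ by $T\times_DX$. Stratify the complement of $X'$ as in (F3). The $j$-th factor kills the groups of the $j$-th stratum, for all $n$. Now use the localization sequences. ∎

For $X'=X^h$ we can choose all $\chi_j(h)\neq1$. For $X'=X^\xi$ we can choose all $d\chi_j(\xi)\ne0$.

## 3. The maps $\tau_h$ and $L_\lambda$

### 3.1. The map $\tau_h$

Let $D_h$ be the Zariski closure of $\langle h\rangle$. For a $D_h$-space $X$, Lemma 2.1 shows that
$$i_*:R(D_h)\otimes K(X^h)\to K^{D_h}(X)$$
becomes an isomorphism after localizing at $h$. Inverting it and evaluating characters at $h$ gives the Lefschetz map $\ell_h:K^{D_h}(X)\to K(X^h)$ of [BFQ, Th3].

Now let $X$ be a $G$-space, and choose $E$ as in (F2) for the group $G_h$. Since $D_h$ is central in $G_h$, it acts on $X_E=X\times_{G_h}E$ through the first factor. The fixed locus is $(X^h)_E$. A class $\alpha\in K^G(X)$ induces a class $\alpha_E\in K^{D_h}(X_E)$. Define
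$$\tau_h(\alpha)=\operatorname{td}(T_{E/G_h})^{-1}\,\tau(\ell_h\alpha_E)$$
in the degrees computed by $E$. Comparing two choices $E,E'$ with $E\times E'$ and using (F1) shows that this is independent of $E$.

For an equivariant bundle $V$, let $V_a$ be the $a$-eigenbundle of $h$ on $X^h$. Put
$$\operatorname{ch}_h(V)=\sum_a a\operatorname{ch}(V_a),\qquad \operatorname{td}_h(V)=\frac{\operatorname{td}(V_1)}{\operatorname{ch}_h\big(\lambda_{-1}((V/V_1)^*)\big)} .$$

**Proposition 3.1.**

1. *$\tau_h$ commutes with proper pushforward and with localization sequences.*
2. *$\tau_h$ commutes with conjugation and with restriction along group homomorphisms.*
3. *$\tau_h(V\alpha)=\operatorname{ch}_h(V)\tau_h(\alpha)$.*
4. *For smooth equivariant $q:X'\to X$, we have $\tau_h(q^*\alpha)=\operatorname{td}_h(T_q)\,(q^h)^*\tau_h(\alpha)$.*

*Proof.* Statements (1)–(3) follow from the same properties of $i_*$, of evaluation at $h$, and of $\tau$.

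For (4), localization and flat base change let us assume that $D_h$ acts trivially on $X$. Then $X'^h$ is smooth over $X$, and $i:X'^h\to X'$ is a regular embedding with normal bundle $N=T_q/(T_q)_1$. After localizing, write $q^*\alpha=i_*\gamma$. The self-intersection formula gives $\lambda_{-1}(N^*)\gamma=(q^h)^*\alpha$. Now apply (F1). ∎

### 3.2. The operator $L_\lambda$

Let $\lambda$ be a cocharacter of $G$, with centralizer $G_\lambda$. Let $\mathbb G_m$ act on $X_E=X\times_{G_\lambda}E$ through $\lambda$ on the first factor. Restriction along the multiplication map $G_\lambda\times\mathbb G_m\to G$, followed by Lemma 2.1, gives
$$CH^G(X)\to CH^{\mathbb G_m}(X_E)\xrightarrow{\ i_*^{-1}\ }CH((X^\lambda)_E)[s,s^{-1}].$$
Here $s$ is the first Chern class of the standard character. As $E$ grows, we obtain
$$L_\lambda:CH_j^G(X,n)\to\prod_i CH_i^{G_\lambda}(X^\lambda,n)\,s^{i-j}.$$
Since $j\le \dim X$, this extends to $\widehat{CH}{}^G(X)$, with values in Laurent series. If $L_\lambda c=0$, then $L_\lambda$ kills every homogeneous component of $c$. The operator in (C2) is this construction for the $G_h$-space $X^h$.

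By construction, $L_\lambda$ commutes with proper pushforward and with restriction of groups. If a bundle $V$ has Chern roots $x_j$ and $\lambda$-weights $w_j$, then $L_\lambda$ replaces $x_j$ by $x_j+w_js$ in characteristic classes of $V$. The proof of Proposition 3.1(4) gives, for smooth $q$,
$$L_\lambda q^*=e_\lambda(T_q)^{-1}(q^\lambda)^*L_\lambda,\qquad e_\lambda(V)=\prod_{w_j\ne0}(x_j+w_js).\tag{3.1}$$
If $\lambda$ is central and acts trivially, then for $c\in CH^G(X)$ the class $L_\lambda c$ is a polynomial in $s$ with constant term $c$. In this case $L_\lambda$ is therefore injective.

**Proposition 3.2.** *The family $\tau(\alpha)$ is a cycle character. The functions in (C1) are regular on the open set $C^\circ\subset C$ where $X^g=X^C$ and $G_g=G_C$.*

*Proof.* Let $D$ be the closed subgroup generated by $C$. It is diagonalizable and has finitely many stabilizers on $X\sqcup G$, where it acts on $G$ by conjugation. So $C^\circ$ is open and dense.

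Form $X_E$ for the group $G_C$. Given $g_0\in C^\circ$, Lemma 2.1 gives $f\in R(D)$ and $\gamma\in R(D)\otimes K((X^C)_E)$ with $f(g_0)\neq0$ and $f\alpha_E=i_*\gamma$. Then $\ell_g\alpha_E=\gamma(g)/f(g)$ near $g_0$. This proves regularity, and hence (C1).

For (C2), take $C=h\lambda(\mathbb G_m)$. By (F2), we may replace $G$ by the diagonalizable group generated by $D$ and a maximal torus of $G_C^0$. Multiplying $\alpha$ by $f\in R(G)$ multiplies both sides of (C2) by $f(h\lambda(e^s)e^\xi)$. This is a unit of $\mathbb C((s))[[\xi]]$ if $f|_C\neq0$.

Both sides commute with closed pushforward. By Lemma 2.1 we may therefore assume that $D$ acts trivially on $X$. By (F4) we may then assume that $\alpha$ comes from $K^{G/D}(X)$. In that case both sides equal $\tau_1(\alpha)$. ∎

## 4. Finiteness, and the local theorem for tori

In §§4–5 the group is a torus $T$. Put $P=\operatorname{Sym}(\mathfrak t^*)$, with irrelevant ideal $P_+$ and completion $\widehat P$. For a $P$-module $N$, let $\Gamma N$ be the submodule of elements killed by some power of $P_+$.

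We use the Nullstellensatz in this form: homogeneous polynomials with no common zero in $\mathfrak t\setminus0$ generate an ideal containing a power of $P_+$.

**Proposition 4.1.** *For every $T$-space $X$ and every $n$, the $P$-module $N_n=\bigoplus_iCH_i^T(X,n)$ is generated in finitely many degrees, and $\Gamma N_n$ is concentrated in finitely many degrees.*

*Proof.* We use induction on $\dim T$. For trivial $T$, the groups vanish outside $-n\le i\le\dim X$.

For $\xi\ne0$, let $S_\xi\supset T_\xi$ be the largest subtorus fixing $X^\xi$ pointwise. Only finitely many tori $S_\xi$ occur. Choose a primitive character $\chi$ that is nontrivial on all of them, and put $x=c_1(\chi)$. By (F4), multiplication by $x$ is injective on each $CH^T(X^\xi)$.

Fix $\xi\neq0$. Choose a homogeneous $f$ with $f(\xi)\ne0$ that kills the kernel and cokernel of $i_*:CH^T(X^\xi)\to N_n$. Suppose that $x^by=0$ in $N_n$, and write $fy=i_*z$. Then $i_*(x^bz)=0$, so $x^bfz=0$. Hence $fz=0$, and so $f^2y=0$.

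Letting $\xi$ vary, we find an integer $a$ such that $P_+^a$ kills all $x$-power torsion in $N_n$. In particular,
$$\Gamma N_n=\ker(x^a|N_n).\tag{4.1}$$

Let $N'_n=\bigoplus_iCH_i^{\ker\chi}(X,n)$. The localization sequence for the zero section of $X\times\mathbb A^1_\chi$ gives, up to degree shifts, an exact sequence of $P$-modules
$$0\to N_n/xN_n\to N_n'\to\ker(x|N_{n-1})\to0 .$$
By induction, $N_n'$ is generated in finitely many degrees. The same then holds for its quotient $\ker(x|N_{n-1})$. That quotient is killed by a power of $P_+$, so it is concentrated in finitely many degrees. This holds for every $n$, and (4.1) gives the assertion about $\Gamma N_n$.

The exact sequence now shows that $N_n/xN_n$ agrees with $N_n'$ outside finitely many degrees. Hence $N_n/P_+N_n$ is concentrated in finitely many degrees. Graded Nakayama completes the proof. ∎

Write $N=CH^T(X)$ and $\widehat N=\widehat{CH}{}^T(X)$. By Proposition 4.1, $\widehat N$ is the $P_+$-adic completion of $N$.

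Call an element of $\widehat N$ *finite* if its components lie in a finitely generated submodule of $N$. Writing $N$ as the union of its finitely generated graded submodules shows that $N\otimes_P\widehat P$ maps isomorphically onto the finite elements.

**Lemma 4.2.** *Let $f_1,\dots,f_r\in P$ be homogeneous and let $y\in\widehat N$. If all $f_jy$ are finite, there is a finite $y'$ with $f_jy'=f_jy$ for all $j$.*

*Proof.* After shifting degrees, $\phi=(f_j):N\to N^r$ is a graded map. Let $y_i$ be the components of $y$. Since $P$ is Noetherian, the module generated by all $\phi(y_i)$ is generated by finitely many of them. So $\phi(y)$ is a finite sum $\sum a_i\phi(y_i)$ with $a_i\in\widehat P$. Take $y'=\sum a_iy_i$. ∎

Let $\widehat R_h$ be the completion of $R(T)$ at $h$. We identify it with $\widehat P$ by $f\mapsto f(he^\xi)$.

**Proposition 4.3.** *The map $\tau_h$ takes finite values and induces an isomorphism*
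$$K^T(X)\otimes_{R(T)}\widehat R_h\ \xrightarrow{\sim}\ CH^T(X^h)\otimes_P\widehat P .\tag{4.2}$$
*Theorem B holds for $T$.*

*Proof.* For finiteness, Lemma 2.1 lets us assume that $D_h$ acts trivially on $X$. By (F4), we may assume that $\alpha$ comes from $T/D_h$. Then $\tau_h\alpha=\tau_1\alpha$, so it suffices to treat $h=1$.

We use induction on $\dim T$, the trivial torus being clear. For $\xi\ne0$, write
$$\prod(1-\chi_j)\,\alpha=i_*\gamma,\qquad \gamma\in K^T(X^\xi),\quad d\chi_j(\xi)\ne0.$$
By (F4) and induction applied to $T/T_\xi$, the class $\tau_1\gamma$ is finite. Hence $\prod c_1(\chi_j)\cdot\tau_1\alpha$ is finite. Letting $\xi$ vary shows that $P_+^a\tau_1\alpha$ consists of finite elements for some $a$.

By Lemma 4.2, $\tau_1\alpha$ differs from a finite element by an element whose components lie in $\Gamma N$. By Proposition 4.1, the latter has only finitely many nonzero components. So $\tau_1\alpha$ is finite.

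By flatness, both sides of (4.2) have localization sequences, and $\tau_h$ respects them. The five lemma reduces us to $X=T/D\times Y$. If $h\notin D$, both sides vanish. If $h\in D$, the map sends $\chi\otimes\gamma$ to $\chi(h)e^{c_1(\chi)}\otimes\tau(\gamma)$, and it is an isomorphism by (F1).

Finally, reduce (4.2) modulo powers of the maximal ideal and pass to the limit. By Proposition 4.1, the right side becomes $\widehat{CH}{}^T(X^h)$. ∎

## 5. Proof of Theorem A for tori

View $K^T(X)$ as a quasi-coherent sheaf $\mathcal K$ on $T=\operatorname{Spec}R(T)$. For open $\Omega\subset T$, let $\mathcal C(\Omega)$ consist of the families $(c_h)_{h\in\Omega}$ that satisfy (C1) and (C2) for $h\in\Omega$. This is a sheaf of $\mathcal O_T$-modules, with $f$ acting on $c_h$ by $f(he^\xi)$.

The map $\tau:\mathcal K\to\mathcal C$ is injective, by (4.2) and faithful flatness of completion. It remains to prove surjectivity on the stalk at each $h$. By Noetherian induction, we may assume surjectivity at every $g$ with $X^g\subsetneq X^h$.

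Let $D$ be the subgroup fixing $X^h$ pointwise, and put $S=D^0$ and $C=hS$. We work on a small affine neighbourhood $\Omega$ of $h$ that avoids $D\setminus C$ and all stabilizers not containing $h$. For $g\in\Omega$ we have $X^g\subset X^h$, with equality exactly when $g\in C$.

Replacing $X$ by $X^h_{\rm red}$ changes neither sheaf on $\Omega$, so we assume that $D$ acts trivially. Write $T=S\times T'$ and $N'=CH^{T'}(X)$. Then
$$CH^T(X)=N'[z],$$
where $z$ denotes coordinates on $\mathfrak s$. We form $\Gamma N'$ over $\operatorname{Sym}(\mathfrak t'^*)$.

Let $\chi_1,\dots,\chi_r$ be a basis of the characters of $T/S$. Put $x_j=c_1(\chi_j)$ and $u_j=\chi_j/\chi_j(h)-1$. The functions $u_j$ cut out $C$. At each point of $C$, the function $u_j$ acts as a unit times $x_j$.

**Step 1. If $c\in\mathcal C(\Omega)$ vanishes off $C$, then $c_g\in(\Gamma N')[[z]]$ for all $g\in C\cap\Omega$.**

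Let $\lambda$ be a nontrivial cocharacter of $T'$. The curve $g\lambda(t)$ meets $C$ in finitely many points, so $L_\lambda c_g=0$ by (C2). The operator $L_\lambda$ is $\mathbb C[z]$-linear. Hence each coefficient $y\in N'$ of each homogeneous component of $c_g$ satisfies $L_\lambda y=0$ for all such $\lambda$.

Given $\xi\in\mathfrak t'\setminus0$, write $fy=i_*w$ with $f$ homogeneous, $f(\xi)\neq0$ and $w\in CH^{T'}(X^\xi)$. A general cocharacter $\lambda$ of $T_\xi$ has $X^\lambda=X^\xi$. For this $\lambda$ we get $L_\lambda w=L_\lambda(fy)=0$. Since $\lambda$ acts trivially on $X^\xi$, it follows that $w=0$. So $fy=0$.

Letting $\xi$ vary gives $y\in\Gamma N'$, as claimed. By Proposition 4.1, a power of each $u_j$ kills $c$.

**Step 2. Near $h$, every $c\in\mathcal C(\Omega)$ is congruent modulo $\tau(\mathcal K)$ to a section vanishing off $C$.**

By the induction hypothesis, $c$ comes from a section of $\mathcal K$ on $\Omega\setminus C$. By quasi-coherence, there are an integer $a$ and sections $\alpha_j\in\mathcal K(\Omega)$ with $u_j^ac=\tau(\alpha_j)$ off $C$. By Step 1, after multiplying by further powers of the $u_j$, these equations hold on all of $\Omega$.

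In particular, each $x_j^ac_h$ is finite. Lemma 4.2 and (4.2) show that the system
$$u_j^a\alpha=\alpha_j\qquad(1\le j\le r)$$
has a solution in $K^T(X)\otimes\widehat R_h$. By faithful flatness it has a solution $\alpha\in\mathcal K_h$. Near $h$, the section $c-\tau(\alpha)$ is killed by every $u_j^a$. It therefore vanishes off $C$.

**Step 3. A section $c$ vanishing off $C$ lies in $\tau(\mathcal K)$ near $h$.**

Write $c_g=c_g(z)\in(\Gamma N')[[z]]$. The module $\Gamma N'$ occupies finitely many degrees. So by (C1), the function $g\mapsto c_g(0)$ agrees on a dense open subset of $C$ with a fraction $A/b$. Here $0\ne b\in\mathcal O(C)$ and $A\in\mathcal O(C)\otimes V$, for a finite-dimensional subspace $V\subset\Gamma N'$.

Fix $g\in C\cap\Omega$. Consider the cocharacters $\lambda$ of $S$ for which $g\lambda(\mathbb G_m)$ meets this open subset. They are Zariski dense in $\mathfrak s$, because a function vanishing on $g\lambda(\mathbb G_m)$ has leading Taylor form at $g$ vanishing at $\lambda$. For these $\lambda$, condition (C2) says that
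$$b(ge^z)\,c_g(z)=A(ge^z)$$
holds at $z=s\lambda$. So it holds identically in $z$.

It follows that $c_g\in V[[z]]$. By faithful flatness, $A/b$ is regular at $g$, with Taylor series $c_g$. Extend its coordinates to a neighbourhood of $h$ using the projection $T\to S\cong C$. Near $h$, this expresses $c$ as an $\mathcal O_T$-linear combination of families $c^v$, for $v\in V$, where $c^v$ equals $v$ on $C$ and $0$ elsewhere.

Let $h'$ be the $T'$-component of $h$. Tensoring with a completed local ring does not change the submodule of elements killed by powers of its maximal ideal. So (4.2), applied to $T'$, gives $\alpha'\in K^{T'}(X)$ killed by a power of $\mathfrak m_{h'}$, with $\tau_{h'}\alpha'=v$. Then $\tau_{g'}\alpha'=0$ for $g'\neq h'$. The inflation of $\alpha'$ to $T$ maps to $c^v$. ∎

## 6. Arbitrary groups

Let $G\subset Q$ be a closed subgroup and put $Y=Q\times_GX$, so that $K^Q(Y)=K^G(X)$.

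For a diagonalizable subgroup $D\subset Q$, the space $(Q/G)^D$ is smooth. Taking $D$-invariants is exact, so $\operatorname{Lie}Q_D$ surjects onto its tangent spaces. Hence $(Q/G)^D$ is a finite union of open and closed $Q_D$-orbits.

In particular, $[Y^h/Q_h]$ is the disjoint union of the stacks $[X^{h_j}/G_{h_j}]$, where the $h_j$ represent the conjugacy classes of $G$ contained in the $Q$-class of $h$. For $h\in G$, write $\gamma\mapsto\gamma|_X$ for the resulting projection $\widehat{CH}{}^{Q_h}(Y^h)\to\widehat{CH}{}^{G_h}(X^h)$.

**Lemma 6.1.** *The rule $c'_h|_X=\operatorname{td}_h(\mathfrak q/\mathfrak g)\,c_h$ defines an isomorphism $\mathcal C(G,X)\cong\mathcal C(Q,Y)$ compatible with $\tau$.*

*Proof.* By the decomposition above, the rule is a bijection on conjugation-invariant families.

Consider the smooth $Q\times G$-equivariant maps $X\leftarrow Q\times X\to Y$. Their relative tangent bundles are $\mathfrak q$ and $\mathfrak g$. Corresponding K-classes on $X$ and $Y$ have the same pullback. Proposition 3.1(4), applied at $(h,h)$, gives compatibility with $\tau$.

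Put $V=\mathfrak q/\mathfrak g$. Applying (3.1) to the induced maps of fixed loci gives
$$(L_\lambda\gamma)|_X=e_\lambda(V_1)^{-1}L_\lambda(\gamma|_X),$$
where $V_1$ is the $h$-fixed part of $V$. On Chern roots one checks that
$$e_\lambda(V_1)^{-1}L_\lambda\operatorname{td}_h(V)=\operatorname{td}_{h\lambda(e^s)}(V).$$

Conditions (C1) and (C2) for $c'$ can be checked on each open and closed piece of $Y^C$. After conjugating, we may assume that $C\subset G$ and that the piece is $Q_C\times_{G_C}X^C$. The components of $\operatorname{td}_g(V)^{\pm1}$ are rational in $g\in C$, so (C1) holds for $c'$ exactly when it holds for $c$. The two displayed identities give the same conclusion for (C2). ∎

**Proof of Theorem A.** By Lemma 6.1, we may assume $G=GL_N$. Let $T$ be a maximal torus. Every semisimple element is conjugate into $T$, so (F2) shows that restriction $\mathcal C(G,X)\to\mathcal C(T,X)^W$ is injective. Its composite with $\tau$ is the isomorphism
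$$K^G(X)=K^T(X)^W\cong\mathcal C(T,X)^W$$
given by §5. So $\tau$ is bijective. Covariance is Proposition 3.1(1). ∎

**Proof of Theorem B.** First let $G=GL_N$ and $h\in T$, and let $W_h$ be the stabilizer of $h$ in $W$. By [EG4, Lemmas 3.1–3.3], the completion of $K^G(X)$ at $h$ is the $W_h$-invariant part of the completion of $K^T(X)$ at $h$. Since $G_h$ is a product of general linear groups with Weyl group $W_h$, we also have $\widehat{CH}{}^{G_h}(X^h)=\widehat{CH}{}^T(X^h)^{W_h}$. Proposition 4.3 gives the result.

In general, embed $G$ in $Q=GL_N$. The map $R(Q)\to R(G)$ is finite, and the maximal ideals over $\mathfrak m_h$ are the $\mathfrak m_{h_j}$ [EG3, Propositions 2.3 and 2.6]. By [EG4, Lemma 3.1], the completion of $K^Q(Y)$ at $h$ is the product of the completions of $K^G(X)$ at the $h_j$.

Each $\tau_{h_j}$ is $\mathfrak m_{h_j}$-adically continuous, by Proposition 3.1(3). By Lemma 6.1, their product is the isomorphism just obtained for $Q$, up to invertible factors. So each factor is an isomorphism.

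Applying this to both $G$ and $G_h$ gives the final assertion. ∎

**Corollary 6.2.** *There are finitely many elements $g\in G$ of finite order such that the corresponding maps $\tau_g$ are jointly injective on $K^G(X)$, for all $n$.*

*Proof.* As above, we reduce to a torus $T$. It is covered by the finitely many sets $C^\circ$, where $C$ is $T$ or a component of an intersection of stabilizers. Choose a torsion point $g$ in each $C^\circ$.

If $\tau_g\alpha=0$, then by (C2) the family $\tau(\alpha)$ vanishes generically on every curve $g\lambda(t)$ in $C$. These curves are dense in $C$. So $\tau(\alpha)$ vanishes on $C^\circ$, by Proposition 3.2. Now apply Theorem A. ∎

## 7. Pushforward to a good quotient

Keep the hypotheses of Theorem C. Thus $\pi$ is affine and $\mathcal O_Y=(\pi_*\mathcal O_X)^G$. The exact functor $F\mapsto(\pi_*F)^G$ induces a map $K^{G\times H}(X)\to K^H(Y)$.

### 7.1. The terms of the formula

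Choose a Borel subgroup $B=TU$, and put $\mathfrak u=\operatorname{Lie}U$. Give the space $\Lambda$ of rational cocharacters of $T$ a $W$-invariant rational inner product. Let $\mathcal S$ be the finite set of identity components of stabilizers of $T$ on $X$. For $\varepsilon\in\Lambda$ and $S\in\mathcal S$, let $\varepsilon_S$ be the orthogonal projection of $\varepsilon$ to the rational cocharacters of $S$.

Choose $\varepsilon$ positive on the roots of $U$ and generic, in the following sense:

* the $\varepsilon_S$ are pairwise distinct;
* a root that vanishes on $\varepsilon_S$ is trivial on $S$.

Genericity excludes only finitely many proper subspaces of $\Lambda$.

For $x\in X$, let $\Lambda(x)$ be the cone of all $\lambda\in\Lambda$ such that $\lim_{t\to0}\lambda(t)bx$ exists for some $b\in B$. It has a unique point $\beta(x)$ nearest to $\varepsilon$ (see §7.2). Put
$$Z_S=\{x\in X^S:\beta(x)=\varepsilon_S\},$$
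with its reduced structure. Write $T=S\times T'$, and let $U_S$ be the centralizer of $S$ in $U$. The following lemma is proved in §7.2.

**Lemma 7.1.** *The set $Z_S$ is open in $X^S$ and stable under $TU_S\times H$. The group $T'U_S$ acts properly on it, and the quotient $M_S$ is proper over $Y$.*

For a coset $C=hS$ and a $T\times H$-space $Z$ on which $S$ acts trivially, a subscript $C$ will denote the fixed locus of $(h,k)$. In particular, $Z_C=Z_S^{(h,k)}$. It is empty for all but finitely many $C$, and it is open in $X^{(h,k)}$ for general $h\in C$.

The map $p_C$ is the pushforward from the Deligne–Mumford stack $[Z_C/T'U_C]$, where $U_C$ is the centralizer of $C$ in $U$. We define it explicitly. Put $Z'=Z_S/U_S$. Choose a finite subgroup $\mu\subset T'$ containing all stabilizers of $T'$ on $Z'$, and put $Z''=Z'/\mu$. Then $Z''$ is a $T'/\mu$-torsor over $M_S$. Define $p_C$ as $1/|\mu|$ times restriction to $T'\times H_k$, followed by
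$$\widehat{CH}{}^{T'\times H_k}(Z_C)\cong\widehat{CH}{}^{T'\times H_k}(Z'_C)\to\widehat{CH}{}^{T'\times H_k}(Z''_C)\cong\widehat{CH}{}^{H_k}(Z''_C/T')\to\widehat{CH}{}^{H_k}(Y^k).$$
The first isomorphism holds because $Z_C\to Z_C'$ is a torsor under the unipotent group $U_C$. The arrows are proper pushforwards.

By (C1), each component of the integrand in Theorem C is a rational function on $C$. Fix $h_0\in C$, and let $S_c$ be the maximal compact subgroup of $S$. The symbol $\int_C$ denotes the average over $h_0\,\varepsilon_S(r)\,S_c$ for real $r\gg0$. The proof will show that this contour avoids the poles.

### 7.2. The stratification

The function $\beta$ is Kempf's optimal destabilizing cocharacter for the point $(x,B)\in X\times G/B$, polarized by $\varepsilon$. Indeed, any cocharacter of $G$ can be conjugated into $B$ by an element of its own parabolic subgroup. This changes neither the existence of the limit nor the weight. For cocharacters of $T$, maximizing $\langle\varepsilon,\lambda\rangle/|\lambda|$ on a cone amounts to finding the point of the cone nearest to $\varepsilon$.

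Put $X_\beta=\{x:\beta(x)=\beta\}$ and $Z_\beta=X_\beta\cap X^\beta$. Let $A_\beta$ be the set of $x$ for which $\lim_{t\to0}\beta(t)x$ exists and lies in $Z_\beta$. Let $L$ and $B_\beta$ be the centralizers of $\beta$ in $G$ and $B$. Let $U_+$ and $U_-$ be the subgroups of $U$ on whose Lie algebras $\beta$ has positive and negative weights.

The Kempf–Ness stratification theorem ([Ke], [Ki, §§12–13], [HL1, §2.1]), applied to $X\times G/B$, gives the following.

* **(K1)** Finitely many $X_\beta$ are nonempty. The set $X_{\le\beta}=X_\beta\cup\bigcup_{|\beta'|<|\beta|}X_{\beta'}$ is open, and $X_\beta$ is closed in it.
* **(K2)** $X_\beta=B\times_{B_\beta U_+}A_\beta\cong U_-\times A_\beta$.
* **(K3)** $L\times_{B_\beta}Z_\beta$ is the semistable locus of $X^\beta\times L/B_\beta$ for the linearization $\varepsilon-\beta$. Its good quotient is projective over $X^\beta/\!/L$.

By Luna's theorem [Lu], $X^\beta/\!/L$ is finite over $Y$. All these assertions are étale local on $Y$, so they follow from the case of affine $X$. All the sets involved are $H$-stable.

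We will also use that the fixed locus of $\beta$ in $X_{\le\beta}$ is $Z_\beta$. To see this, let $x$ be fixed by $\beta$. Then $\beta\in\Lambda(x)$. The identity $|\varepsilon-\beta'|^2=|\varepsilon|^2-|\beta'|^2$ holds for every stratum label $\beta'$, so $|\beta(x)|\ge|\beta|$.

*Proof of Lemma 7.1.* Let $x\in Z_\beta$, and let $S$ be the identity component of its stabilizer in $T$. All cocharacters of $S$ lie in $\Lambda(x)$, and $\beta$ is one of them. So $\beta=\varepsilon_S$. By genericity, $S$ depends only on $\beta$. Thus $Z_\beta=Z_S$, the torus $S$ is central in $L$, and $B_\beta=TU_S$.

A closed orbit in the semistable locus of (K3) has a reductive stabilizer, which we may take inside $B_\beta$. Its identity component is therefore a torus. After conjugation by $B_\beta$ this torus lies in $T$, so it equals $S$.

By semicontinuity, $L/S$ acts with finite stabilizers on the whole semistable locus. So every semistable point is stable for $L/S$, and the action is proper. The remaining assertions follow from (K3) and Luna's theorem. ∎

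### 7.3. Proof of Theorem C

By (F2), we may replace $H$ by the closed subgroup generated by $k$ and a maximal torus of $H_k^0$. So we assume that $H$ is diagonalizable. Below, $\chi$ denotes a character of $T\times H$.

**Step 1. Decomposition by local cohomology.**

Since $R\Gamma(G/B,\mathcal O)=\mathbb C$, the sheaf $(\pi_*F)^G$ is the derived pushforward of $F$ from $[X/B]$ to $Y$. By (K1), this pushforward has a finite functorial filtration. Its graded pieces $\Phi_\beta(F)$ are the derived pushforwards of $R\Gamma_{X_\beta}(F|_{X_{\le\beta}})$.

*Claim.* For every bounded coherent $B\times H$-equivariant complex $F$ on $X_{\le\beta}$, the complex $\Phi_\beta(F)$ is bounded and coherent. Moreover, $\Phi_\beta(\chi F)=0$ when $\langle\chi,\beta\rangle\ll0$.

To prove this, we may forget $H$ and work étale locally on $Y$. We may then embed $X$ as a closed subscheme of a representation $V$. The stratification is induced from $V$, so we may assume $X=V$. Genericity of $\varepsilon$ is not needed here.

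Now $j:X_\beta\to X_{\le\beta}$ is an embedding of smooth spaces. Let $\mathcal N$ be its normal bundle. The local cohomology has an exhaustive filtration whose pieces are, up to a fixed shift,
$$Lj^*F\otimes\det\mathcal N\otimes\operatorname{Sym}^a\mathcal N,\qquad a\ge0 .$$
Push these forward along $[A_\beta/B_\beta U_+]\to[Z_\beta/B_\beta]$. This amounts to pushing along the vector bundle $A_\beta\to Z_\beta$ and forming the Chevalley–Eilenberg complex of $\mathfrak u_+$.

The $\beta$-weights are strictly negative on the fibre coordinates of $A_\beta$, on $\mathfrak u_+^*$, and on $V/V_{\ge0}$, which generates $\mathcal N|_{A_\beta}$. So the weights of the result are bounded above, and each weight space is a bounded coherent complex.

Only weight zero contributes to the pushforward from $[Z_\beta/B_\beta]$, and that pushforward preserves coherence by (K3). This proves the claim.

By additivity,
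$$(\pi_*\alpha)^G=\sum_\beta\Phi_\beta(\alpha).\tag{7.1}$$
The complexes satisfying the vanishing with a given bound form a stable subcategory, and these subcategories exhaust the bounded coherent complexes. K-theory commutes with filtered unions. Hence, for each class $\alpha$,
$$\Phi_\beta(\chi\alpha)=0\quad\text{for }\langle\chi,\beta\rangle\ll0.\tag{7.2}$$

**Step 2. Reduction to $Z_S$.**

Fix $\beta=\varepsilon_S$. Let $\Psi:K^{B_\beta\times H}(Z_S)\to K^H(Y)$ be the pushforward, and let $i:Z_S\to X_{\le\beta}$ be the inclusion. Using (F2), we identify equivariant K-theory for $B$, $B_\beta U_+$ and $B_\beta$ with that for $T$.

Call a product of factors $1-\chi$ *admissible* if $\langle\chi,\beta\rangle\ne0$ for every factor. The cocharacter $\beta$ has no fixed points on $X_{\le\beta}\setminus X_\beta$ or on $A_\beta\setminus Z_S$. So Lemma 2.1 gives admissible $f,f'$ such that:

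* $f\alpha|_{X_{\le\beta}}$ is the pushforward of a class $\alpha_1$ on $X_\beta$;
* $f'\alpha_2$ is the pushforward of a class $\gamma$ on $Z_S$, where $\alpha_2$ is the class on $A_\beta$ corresponding to $\alpha_1$ under (K2).

Additivity for the Chevalley–Eilenberg complex gives
$$\Phi_\beta(\chi ff'\alpha)=\Psi\big(\chi\,\lambda_{-1}(\mathfrak u_+^*)\,\gamma\big).$$
As a $T\times H$-space, $X_\beta$ is $\mathfrak u_-\times A_\beta$, and $\alpha_1$ is the pullback of $\alpha_2$. So the pushforward of $\alpha_2$ to $X_\beta$ is $\lambda_{-1}(\mathfrak u_-^*)\alpha_1$.

Put $\delta=\lambda_{-1}(\mathfrak u_-^*)ff'$, which is admissible, and put $\eta=\lambda_{-1}((\mathfrak u/\mathfrak u_S)^*)$. We obtain
$$\delta\alpha|_{X_{\le\beta}}=i_*\gamma,\qquad \Phi_\beta(\chi\delta\alpha)=\Psi(\chi\eta\gamma)\quad\text{for all }\chi.\tag{7.3}$$

**Step 3. The formula on $Z_S$.**

We show that every class $\gamma$ on $Z_S$ satisfies
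$$\tau_k\Psi(\gamma)=\sum_{C\in T/S}\int_Cp_C\big(\operatorname{td}_h(\mathfrak u_S)^{-1}\tau_{(h,k)}\gamma\big)\,dh.\tag{7.4}$$
The class $\gamma$ descends to $Z'$. By Proposition 3.1(4), passing to $Z'$ absorbs the factor $\operatorname{td}_h(\mathfrak u_S)^{-1}$. Both sides then depend only on the pushforward of the class along the finite map $Z'\to Z''$.

The group $D=S\times\mu$ acts trivially on $Z''$, and $q:Z''\to M_S$ is a $T/D$-torsor. By (F4), it suffices to treat classes $\psi\,q^*\sigma$. Here $\sigma\in K^H(M_S)$, and $\psi$ is a character of $T$ that is either equal to $1$ or nontrivial on $D$. The left side of (7.4) is the pushforward of $\tau_k\sigma$ in the first case, and zero in the second.

On the right side,
$$\tau_{(h,k)}(\psi\,q^*\sigma)=\psi(h)\,e^{c_1(\psi)}\,q^*\tau_k\sigma .$$
The space $Z''_C$ depends only on the coset $hD$. As this coset varies, the spaces $Z''_C/T'$ partition $M_S^k$ into open and closed subsets, according to how $k$ acts on the fibres of $q$. Finally, orthogonality of characters gives
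$$\frac1{|\mu|}\sum_{C\subset hD}\int_C\psi\,dh=\begin{cases}1&\text{if }\psi=1,\\0&\text{if }\psi|_D\ne1.\end{cases}$$
This proves (7.4).

**Step 4. Summation.**

Expand $\delta^{-1}$ as a product of geometric series in characters with $\langle\chi,\beta\rangle<0$, times a monomial. Let $d_m$ be the finite sum of the terms of $\beta$-weight at least $-m$. The weights in $d_m\delta-1$ tend to $-\infty$. So (7.2) and (7.3) give
$$\Phi_\beta(\alpha)=\Psi(d_m\eta\gamma)\qquad\text{for }m\gg0.$$

Apply (7.4) to the right side. On the contour, $|\chi(h,k)|$ is a constant times $r^{\langle\chi,\beta\rangle}$. For $r\gg0$, the series $\operatorname{ch}_{(h,k)}(d_m)$ therefore converges to $\operatorname{ch}_{(h,k)}(\delta)^{-1}$, uniformly on the contour in each degree. In each degree the integrands lie in a fixed finite-dimensional space, so we may pass to the limit.

For general $h\in C$, equation (7.3) and the definition of $\operatorname{td}_h$ give
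$$\operatorname{ch}_{(h,k)}(\delta)^{-1}\tau_{(h,k)}\gamma=\tau_{(h,k)}(\alpha)|_{Z_C},\qquad \operatorname{ch}_h(\eta)\operatorname{td}_h(\mathfrak u_S)^{-1}=\operatorname{td}_h(\mathfrak u)^{-1}.$$
Hence $\tau_k\Phi_\beta(\alpha)$ is the sum of the terms indexed by $S$ in Theorem C. Summing over $\beta$ and using (7.1) completes the proof. ∎

### 7.4. Euler characteristics

Take $H=1$ and $n=0$ in Theorem C, and push forward to a point.

**Corollary 7.2.** *If $X$ is smooth and $Y$ is proper, then every equivariant vector bundle $V$ satisfies*
$$\chi([X/G],V)=\sum_{S,C}\int_C\deg p_C\left(\operatorname{ch}_h(V)\,\frac{\operatorname{td}_h(T_X)}{\operatorname{td}_h(\mathfrak u)}\right)dh .$$

For example, let $G=SL_2$, let $B$ be upper triangular, and take $X=\mathbb C^2$ and $V=\operatorname{Sym}^m\mathbb C^2\otimes\mathcal O_X$. For $S=1$, the space $Z_S=\{x_2\ne0\}$ is a free $B$-orbit, and it contributes $m+1$. For $S=T$, the space $Z_S$ is the origin, and it contributes
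$$\oint_{|t|\gg1}\frac{t^m-t^{-m-2}}{(1-t)(1-t^{-1})}\,\frac{dt}{2\pi i\,t}=-m .$$
The total is $1$, which is the multiplicity of $\operatorname{Sym}^m\mathbb C^2$ in $\mathbb C[x_1,x_2]$.
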